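\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Infinitely many solutions to a one-sided superlinear Dirichlet problem with arbitrary forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
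We study the problem
\[
-\Delta u=\lambda u+u_+^p+h\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
where $\Omega\subset\R^N$ is a smooth bounded domain, $N\ge2$, and $p>1$ is subcritical. If $\lambda$ does not exceed the first eigenvalue $\lambda_1$, some forcing terms admit no solution. We prove that for $\lambda>\lambda_1$, \emph{every} H\"older continuous $h$ admits \emph{infinitely many} solutions. Thus the operator is surjective and has no a priori bounds. This holds for all $\lambda>\lambda_1$ and all subcritical $p$ if $N=2$ or $\Omega$ is convex, and outside a thin set of parameters in every other domain. The solutions have any large number of positive bumps, which equidistribute on the coincidence set of an obstacle problem. The proof combines a max-min argument, a mean-field limit and a change of variables that removes the unstable long-wave modes.
\end{abstract}

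\section{Introduction}

The semilinear Dirichlet problem
\[
-\Delta u=g(u)+h(x)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
describes steady states of reaction--diffusion processes and equilibria of loaded membranes. If the medium responds differently to positive and negative displacements, as in models of suspension bridges \cite{LM}, the limits $g_\pm=\lim_{s\to\pm\infty}g(s)/s$ are different. The basic question is which $h$ admit a solution, and how many. Ambrosetti and Prodi \cite{AP} answered it when $g''>0$ and $0<g_-<\lambda_1<g_+<\lambda_2$, where $\lambda_j$ are the Dirichlet eigenvalues.

The standard model with one infinite limit is
\begin{equation}\label{P}\tag{$P$}
-\Delta u=\lambda u+u_+^p+h\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.
\end{equation}
Throughout, $\Omega\subset\R^N$ is a smooth bounded domain, $N\ge2$, $p>1$, $(N-2)p<N+2$, and $h\in C^\alpha(\overline\Omega)$ with $0<\alpha<1$. Testing \eqref{P} with the first eigenfunction $\varphi_1>0$ gives
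\begin{equation}\label{obstruction}
\int_\Omega h\varphi_1=\int_\Omega\big((\lambda_1-\lambda)u-u_+^p\big)\varphi_1 .
\end{equation}
For $\lambda\le\lambda_1$ the right side is bounded above, so \eqref{P} is not always solvable. The case $\lambda<\lambda_1$ is the superlinear Ambrosetti--Prodi problem \cite{KW,dFS}. The case $\lambda=\lambda_1$ is treated in \cite{CFS,CD}, under restrictions on $p$.

For $\lambda>\lambda_1$ this obstruction disappears. If $\lambda$ is not an eigenvalue, Ruf and Srikanth \cite{RS} found two solutions for $h=h_0+t\varphi_1$ with $t$ large. See de Figueiredo \cite{dF} for more general nonlinearities and \cite{dFY} for the critical exponent. In their work on the Lazer--McKenna conjecture, Dancer and Yan \cite{DY} constructed multi-peak solutions when the multiple of $\varphi_1$ in the forcing tends to infinity. These results start from a negative solution, which exists only for special $h$. Results giving infinitely many solutions for a fixed $h$, such as \cite{BL,MP2}, concern nonlinearities that are superlinear on both sides. To our knowledge, two basic questions have remained open for $\lambda>\lambda_1$ and $N\ge2$:
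\begin{center}
\emph{Is \eqref{P} solvable for every $h$? Is its set of solutions bounded?}
\end{center}
Our main result answers the first question positively and the second negatively.

\begin{theorem}\label{thm1}
There are a compact interval $I\subset(\lambda_1,\infty)$ and a countable set $S$, depending only on $\Omega$, and finite sets $P_\lambda$, depending only on $\Omega$ and $\lambda$, with the following property. Let $\lambda>\lambda_1$ and assume one of the conditions
\begin{itemize}
\item[\rm(A$_1$)] $N=2$;
\item[\rm(A$_2$)] $\Omega$ is convex;
\item[\rm(A$_3$)] $\lambda\notin I$;
\item[\rm(A$_4$)] $\lambda\notin S$ and $p\notin P_\lambda$.
\end{itemize}
Then for every $h\in C^\alpha(\overline\Omega)$ and every sufficiently large integer $k$, problem \eqref{P} has a solution $u_k\in C^{2,\alpha}(\overline\Omega)$ such that $\{u_k>0\}$ has exactly $k$ components.
\end{theorem}

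Together with \eqref{obstruction}, this gives a complete answer in planar domains and in convex domains.

\begin{corollary}
If $N=2$ or $\Omega$ is convex, the map $u\mapsto-\Delta u-\lambda u-u_+^p$ from $\{u\in C^{2,\alpha}(\overline\Omega):u|_{\partial\Omega}=0\}$ to $C^\alpha(\overline\Omega)$ is surjective if and only if $\lambda>\lambda_1$. In that case all its fibers are infinite.
\end{corollary}

The shape of the solutions is governed by the obstacle problem
\begin{equation}\label{Pinf}\tag{$P_\infty$}
-\Delta v_*=\lambda v_*-\lambda\one_D,\quad 0<v_*\le1\ \text{ in }\Omega,\qquad D=\{v_*=1\},\qquad v_*|_{\partial\Omega}=0,
\end{equation}
whose solution is constructed in Section \ref{s2}.

\begin{theorem}\label{thm2}
For the solutions of Theorem \ref{thm1} there are numbers $A_k\to\infty$ such that $-u_k/A_k\to v_*$ in $L^q(\Omega)$ for all $q<\infty$, and $(u_k)_+^p/A_k\wto\lambda\one_D$ as measures. Moreover,
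\[
A_k=Ck^{\frac{2}{(N-2)(p-1)}}\ \text{ if }N\ge3,\qquad
\frac{\log A_k}{k}\to\frac{4\pi}{(p-1)\lambda|D|}\ \text{ if }N=2 .
\]
In particular, the solutions of \eqref{P} are not bounded in $L^1(\Omega)$.
\end{theorem}

\begin{remark}
No symmetry is assumed, and $\lambda$ may be an eigenvalue. For nonconvex domains in dimension $N\ge3$ we do not treat the parameters excluded by both (A$_3$) and (A$_4$). They arise from condition \eqref{N} below, and we do not know whether they are true exceptions.
\end{remark}

\subsection{Sketch of the proof of Theorem \ref{thm1}}

We look for $u=-Av$, where $A$ is large and $v$ is close to $v_*$ away from $k$ small balls.
\begin{itemize}
\item[Step 1.] For $k$ points at mutual distance at least $\kappa k^{-1/N}$, we solve the equation up to Lagrange multipliers and a finite-dimensional component $y$ of $v$.
\item[Step 2.] We eliminate $y$ by a saddle point reduction and maximize over the points.
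\item[Step 3.] We show that the maximizing points equidistribute on $D$.
\item[Step 4.] If a constraint were active, relocating one bump would increase the energy. Hence the multipliers vanish.
\end{itemize}

Maximization over the positions of the bumps follows Molle and Passaseo \cite{MP} and Cerami, Passaseo and Solimini \cite{CPS}. Estimates for adding one bump, uniform in $k$, appear in Ao and Wei \cite{AW}. For saddle point reductions see \cite{Am}. Step 4 adapts Lieb's separation argument for Coulomb systems, as presented in \cite{RNS}.

The particular difficulty here is that no large forcing term confines the bumps. They create their own confining field, and for $N\ge3$ this field can have many unstable modes when the bumps are held fixed. We therefore move the bumps by a diffeomorphism that depends on $y$. This preserves the critical points and adds a positive term to the second variation (Lemma \ref{expansion}).

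\subsection{Further notations}

We write $\|\cdot\|$ for the norm of $H^1_0(\Omega)$, $\langle f,g\rangle=\int fg$, and
\[
Q(v,w)=\int_\Omega(\nabla v\cdot\nabla w-\lambda vw),\qquad Q(v)=Q(v,v),\qquad \theta=2-\tfrac12(N-2)(p-1).
\]
Thus $\theta=2$ if $N=2$, and $0<\theta<2$ if $N\ge3$. The standard fundamental solution of $-\Delta$ is $\Gamma_0$, and $\Gamma_\lambda$ is a real radial fundamental solution of $-\Delta-\lambda$. Distances between measures are taken in the bounded Lipschitz metric. By Schauder theory we may assume $\alpha\le p-1$.

\subsection{Structure of the paper}

Section \ref{s2} treats the limit problems. Section \ref{s3} sets up the max-min argument, and Section \ref{s4} studies the maximizers. Both theorems are proved in Section \ref{s5}.

\section{Preliminary results}\label{s2}

\subsection{The obstacle problem}

As in \cite{DD}, we obtain $v_*$ from the logistic equation. Let $v_n$ be the unique positive solution of $-\Delta v=\lambda v(1-v^n)$ in $H^1_0(\Omega)$. Positive sub- and supersolutions of this equation obey the comparison principle. Hence $0<v_n<1$, and $v_n$ increases with $n$, $\lambda$ and $\Omega$. Since $0\le-\Delta v_n\le\lambda$, the functions $v_n$ converge in $C^1(\overline\Omega)$ to some $v_*\in\bigcap_{q<\infty}W^{2,q}(\Omega)$.

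On the compact set $D=\{v_*=1\}$ we have $\nabla v_*=0$, and $\nabla^2v_*=0$ almost everywhere. Thus $v_*$ solves \eqref{Pinf}, and
\begin{equation}\label{Dpos}
\lambda\int_D\varphi_1=(\lambda-\lambda_1)\int_\Omega v_*\varphi_1>0,\qquad Q(v_*)=-\lambda|D| .
\end{equation}
As $v_*$ is a positive null function of $-\Delta-\lambda+\lambda\one_D$,
\begin{equation}\label{ground}
Q(w)+\lambda\int_Dw^2>0\qquad\text{for all }w\in H^1_0(\Omega)\setminus\R v_* .
\end{equation}

Define
\begin{gather*}
H(w)=Q(w)+(\theta-1)\lambda\int_Dw^2,\\
\cH=\{w\in H^1_0(\Omega):\nabla w=0\text{ a.e. in }D\},\qquad
\cH^0=\{w\in C_c^\infty(\Omega):\nabla w=0\text{ near }D\}.
\end{gather*}
For $N\ge3$ we need the following property, where $\cX=\{w\in H^1_0(\Omega):H(w,E^-)=0\}$:
\begin{equation}\label{N}\tag{$\mathcal N$}
\begin{gathered}
\text{there is a finite-dimensional space }E^-\subset\cH^0\text{ such that}\\
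H\text{ is negative definite on }E^-\text{ and positive definite on }\cH\cap\cX.
\end{gathered}
\end{equation}
For $N=2$ we set $E^-=\{0\}$ and $\cX=\{w:\langle w,\varphi_1\rangle=0\}$. Then $H$ is positive definite on all of $\cX$, by \eqref{ground}.

\begin{lemma}\label{lemN}
Let $N\ge3$. The sets $I,S,P_\lambda$ can be chosen so that each of {\rm(A$_2$)--(A$_4$)} implies \eqref{N}.
\end{lemma}

\begin{proof}
First, \eqref{N} holds whenever $H$ is positive definite on a subspace of $\cH$ of codimension one. Indeed, any $w\in H^1_0(\Omega)$ that is locally constant near $D$ lies in $\overline{\cH^0}$. Hence so does $v_*=\lim_{\delta\to0}\min\{v_*,1-\delta\}$. Since $H(v_*)=(\theta-2)\lambda|D|<0$, there is a line $E^-\subset\cH^0$ on which $H$ is negative. A nonzero $w\in\cH\cap\cX$ with $H(w)\le0$ would then give a plane in $\cH$ on which $H\le0$, which is impossible.

\emph{Condition} (A$_2$). The functions $v_n$ are log-concave \cite{Li,Ko}. Precisely, $f=-\log v_n$ solves $\Delta f=|\nabla f|^2+b(f)$ with $b(f)=\lambda(1-e^{-nf})$ increasing and concave. Korevaar's concavity maximum principle shows that $f$ is convex in uniformly convex domains, and the general case follows by exhaustion. So $D$ is convex, and each $w\in\cH$ is constant on $D$. If this constant is zero and $w\ne0$, then $H(w)>0$ by \eqref{ground}.

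\emph{Condition} (A$_3$). As $\lambda\downarrow\lambda_1$, \eqref{Dpos} gives $|D|\to0$. Hence $H(w)\ge Q(w)-\lambda\int_Dw^2>0$ for nonzero $w\perp\varphi_1$.

Now let $\lambda\to\infty$. In a ball of fixed radius, $v_*$ is radial and superharmonic, so $D$ is a concentric ball. The remaining shell has first eigenvalue $\lambda$, with Neumann data inside and Dirichlet data outside. Its thickness is therefore $(\pi/2+o(1))\lambda^{-1/2}$. For general $\Omega$, comparison with interior balls shows that $D$ contains the connected set $\Omega'=\{\dist(\cdot,\partial\Omega)>2\lambda^{-1/2}\}$. The collar $\Omega\setminus\overline{\Omega'}$ has first Dirichlet eigenvalue $(\pi^2/4+o(1))\lambda>2\lambda$. Thus $H(w)>0$ for all nonzero $w\in\cH$ whose constant value on $\Omega'$ is zero.

\emph{Condition} (A$_4$). We indicate the dependence on $\lambda$ by a subscript. Let $\lambda'>\lambda$. The function $v_{*,\lambda'}-v_{*,\lambda}\ge0$ is strictly superharmonic off $D_{\lambda'}$, so it is positive in $\Omega\setminus D_\lambda$. Take an open set $U$ with $D_\lambda\subset U\Subset\Omega$. For small $|a|$ and large $n$ we have $v_{n,\lambda'}\ge v_{n,\lambda}(\cdot+a)$ on $\partial U$, and hence in $U$. It follows that $D_\lambda$ lies in the interior of $D_{\lambda'}$, so $\cH_{\lambda'}\subset\overline{\cH^0_\lambda}$.

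The spaces $\cH_\lambda\ominus\overline{\cH^0_\lambda}$ are therefore mutually orthogonal. By separability, $\overline{\cH^0_\lambda}=\cH_\lambda$ for all $\lambda$ outside a countable set $S$.

By \eqref{ground}, $Q(w)+2\lambda\int_Dw^2$ defines an equivalent scalar product on $\cH$. The form $H|_\cH$ is degenerate only if $1/(3-\theta)>1/3$ is an eigenvalue of the compact form $\lambda\int_Dw^2$ in this scalar product. This defines a finite set $P_\lambda$. Under (A$_4$), density lets us choose a maximal negative subspace $E^-$ of $\cH$ inside $\cH^0$. Then $H$ is nonnegative and nondegenerate on $\cH\cap\cX$, which proves \eqref{N}.
\end{proof}

From now on we assume only that $N=2$ or that \eqref{N} holds.

\subsection{A single bump in an external field}

A regular radial solution of $-\Delta W=W_+^p$ in $\R^N$ with $W(0)>0$ is decreasing. Since $p$ is subcritical, it vanishes on some sphere $|x|=R/2$. Put
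\[
B=B(0,R),\qquad M=\int W_+^p,\qquad W_a(x)=aW(a^{(p-1)/2}x).
\]
We use the scaling $W\mapsto W_a$ to arrange that $W(\infty)=-1$ if $N\ge3$, and $M=1$ if $N=2$. Note that $\int(W_a)_+^p=Ma^{\theta-1}$. Fix a smooth nondecreasing $\phi:\R\to\R$ with $\inf\phi>0$ and bounded $\phi',\phi''$, such that
\[
\phi(a)=Ma^\theta/\theta\qquad\text{for }\tfrac12\le a\le2 .
\]
For a small radius $r>0$, set
\begin{equation}\label{scales}
\tau=\begin{cases}1,&N\ge3,\\ 2\pi/\log(1/r),&N=2,\end{cases}\qquad
\eps=\tau r^{N-2},\qquad A=\tau^{-1}r^{-\frac2{p-1}},
\end{equation}
and $\Gamma^r(x)=r^{N-2}\Gamma_\lambda(rx)$. We measure fields $e\in C(\overline B)$ by
\[
\|e\|_\tau=|e(0)|+\tau^{-1}\|e-e(0)\|_\infty .
\]

\begin{lemma}\label{bump}
There is $\delta_0\in(0,\frac14)$ such that, for small $r$ and $\|e-1\|_\tau<\delta_0$, the system
\begin{equation}\label{one}
w=\Gamma^r*s-e/\tau+\mu\cdot x\ \text{ in }B,\qquad s=w_+^p\one_B,\qquad\int xs=0
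\end{equation}
has a unique solution $(w,\mu)\in C(\overline B)\times\R^N$ near $(W,0)$. It is $C^1$ in $(e,r)$, and is bounded in $C^{1,\alpha}$ as a function of $e$, uniformly in $r$. Moreover, $w\le-c_0<0$ near $\partial B$, and $s=s(e)$ satisfies $\int s\ge M/2$. The functional
\[
\phi_r(e)=\tau\Big(\frac p{p+1}\int_Bw_+^{p+1}-\frac12\langle s,\Gamma^r*s\rangle\Big)+\langle s,e\rangle
\]
satisfies $\phi_r'(e)f=\langle s(e),f\rangle$. For constant fields $e=a$, as $r\to0$, we have $w\to W_a$ uniformly and $\phi_r\to\phi$ in $C^2$.
\end{lemma}

\begin{proof}
Write $e=a+\tau f$ with $f(0)=0$. The first equation in \eqref{one} is equivalent to
\[
\tau w(0)=\tau(\Gamma^r*s)(0)-a,\qquad
w-w(0)=\Gamma^r*s-(\Gamma^r*s)(0)-f+\mu\cdot x .
\]
In $L^1_{\rm loc}$ we have $\Gamma^r\to\Gamma_0$ if $N\ge3$, and $\Gamma^r-1/\tau\to\Gamma_0+{\rm const}$ if $N=2$. The system therefore converges locally in $C^{1,\alpha}$ to a limit system, whose first equation is $\int s=a$ when $N=2$. For $f=0$ the limit system is solved by $(W_a,0)$. Its linearization at $(W,0)$ is Fredholm of index zero. To apply the implicit function theorem we check that it is injective.

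An element of the kernel satisfies
\[
\dot w=\Gamma_0*\dot s+b+\dot\mu\cdot x,\qquad \dot s=pW_+^{p-1}\dot w,\qquad\int x\dot s=0,
\]
with $b=0$ if $N\ge3$, and $\int\dot s=0$ if $N=2$. Testing with $\partial_j(W_+^p)$ and using $\Gamma_0*\partial_j(W_+^p)=\partial_jW$ gives $\dot\mu=0$. So $\dot w$ extends to a bounded entire solution of $-\Delta\dot w=pW_+^{p-1}\dot w$, which tends to zero if $N\ge3$.

Expand $\dot w$ in spherical harmonics. The regular radial solution $W+\frac{p-1}2x\cdot\nabla W$ tends to $-1$ if $N\ge3$ and is unbounded if $N=2$, so it does not occur. In degree one the regular solution is $W'$. Since $W'<0$, Sturm comparison excludes higher degrees. Thus $\dot w=\sum c_j\partial_jW$, and $\int x\dot s=0$ gives $c_j=0$.

When $\phi_r$ is differentiated, the terms containing $\dot s$ add up to $\tau\mu\cdot\int x\dot s=0$. This gives $\phi_r'=s$. For constant $a$, scaling shows that $\lim\phi_r(a)$ is homogeneous of degree $\theta$, and its derivative is $Ma^{\theta-1}$. So the limit is $\phi$. The uniform $C^{2,\alpha}$ bound gives convergence in $C^2$.
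\end{proof}

\subsection{The mean-field functional}

Put $\nu_*=(\lambda/M)\one_D\,dx$ and $m_*=\nu_*(D)$. Choose a sequence $\xi_l\in C_c^\infty(\Omega;\R^N)$ that is dense in $L^2$, and let
\[
\ell_l(w)=\int_D\nabla w\cdot\xi_l .
\]
For some $n$, the form $H+2\lambda\sum_{l\le n}\ell_l^2$ is coercive on $\cX$. Otherwise there are $w_n\in\cX$ with $\|w_n\|=1$ on which the $n$-th form is at most $1/n$. Since $H$ is a compact perturbation of the Dirichlet form, a weak limit $w$ satisfies $w\ne0$, $H(w)\le0$ and $\sum_l\ell_l(w)^2<\infty$. The last property and density give $w\in\cH$, a contradiction. We fix such an $n$, taking $n=0$ if $N=2$.

Let $E_0$ be the span of the eigenfunctions with eigenvalue at most $\lambda$. Give $H^1_0(\Omega)$ the equivalent scalar product which is the orthogonal sum of the $L^2$ product on $E_0$ and of $Q$ on the $L^2$-complement of $E_0$. Let $E\supset E_0$ be the span of $E^-$ and the first $m$ eigenfunctions. Let $\Pi$ be the orthogonal projection onto $E$, and set $F=E^\perp$ and $E^+=E\cap\cX$. Then $Q(E,F)=0$ and $Q$ is coercive on $F$. If $N\ge3$, then $E=E^-\oplus E^+$. If $N=2$, then $E^+$ is a hyperplane of $E$.

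As $m\to\infty$, the $L^2$ norm and the functionals $\ell_1,\dots,\ell_n$ tend to zero uniformly on the unit ball of $F$. In particular, so does $H(\cdot,y^-)$ for each $y^-\in E^-$. We can therefore fix $m$ so large that
\begin{align}
H(w)+2\lambda\sum_{l\le n}\ell_l(w)\ell_l(\Pi w)&\ge c\|w\|^2&&\text{on }E^+\oplus F,\label{coer}\\
Q(\psi)&\ge4\|\phi''\|_\infty\int\psi^2\,d\nu_*&&\text{on }F.\label{conv}
\end{align}

Define $Kf\in F$ by $Q(Kf,\psi)=\langle f,\psi\rangle$ for all $\psi\in F$. Then $(-\Delta-\lambda)K$ differs from the identity by a finite-rank operator with smooth kernel. The kernel of $K$ is symmetric, and $K(x,x')-\Gamma_\lambda(x-x')$ is smooth in $\Omega\times\Omega$. With $y_*=\Pi v_*$, we have
\begin{equation}\label{vstar}
v_*=y_*-K(\lambda\one_D).
\end{equation}

For $y\in E$ near $y_*$, the map
\[
\Phi_y={\rm id}+\sum_{l\le n}\ell_l(y-y_*)\xi_l
\]
is a $2$-bi-Lipschitz diffeomorphism of $\Omega$. It is the identity when $y-y_*\in E^-$. For a nonnegative measure $\nu$ with bounded density, set
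\[
\cG(\nu,v)=\frac12Q(v)+\int\phi(v\circ\Phi_{\Pi v})\,d\nu,\qquad
G(\nu,y)=\min_{\psi\in F}\cG(\nu,y+\psi).
\]
Write $G_*=\cG(\nu_*,v_*)$. By \eqref{Dpos}, $G_*=0$ if $N=2$.

\begin{lemma}\label{expansion}
As $w\to0$ in $H^1_0(\Omega)$,
\[
\cG(\nu_*,v_*+w)=G_*+\frac12H(w)+\lambda\sum_{l\le n}\ell_l(w)\ell_l(\Pi w)+o(\|w\|^2).
\]
\end{lemma}

\begin{proof}
Without the diffeomorphism, Taylor's formula and \eqref{Pinf} give $G_*+\frac12H(w)+o(\|w\|^2)$. Put $v=v_*+w$ and $\xi=\sum_{l\le n}\ell_l(\Pi w)\xi_l$. The diffeomorphism adds
\[
\frac\lambda M\int_0^1\!\!\int_D\big(\phi'(v)(\nabla v_*+\nabla w)\big)(x+t\xi(x))\cdot\xi(x)\,dx\,dt .
\]
Since $v_*\in H^2$ and $\nabla v_*$, $\nabla^2v_*$ vanish a.e. on $D$, we have $\|\nabla v_*(\cdot+t\xi)\|_{L^2(D)}=o(\|w\|)$. In the term with $\nabla w$, change variables to $x+t\xi(x)$. The resulting coefficient of $\nabla w$ differs from $\lambda\one_D\xi$ by $o(\|w\|)$ in $L^2$. The added term is thus $\lambda\int_D\nabla w\cdot\xi+o(\|w\|^2)$.
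\end{proof}

\section{The max-min argument}\label{s3}

\subsection{The localized system}

Choose $\delta_1\in(0,\delta_0/2)$ so that all functions of $E^-$ are locally constant on a neighborhood of $\{v_*\ge1-\delta_1\}$. For $N=2$ take this neighborhood to be $\Omega$. Finitely many of its components meet $D$. Intersecting them with $\{v_*>1-\delta_1\}$ gives open sets $\cO_1,\dots,\cO_J$ with disjoint closures. Their union $\cO$ contains $D$, and $v_*=1-\delta_1$ on $\partial\cO$.

Let $\kappa\in(0,1/5)$ satisfy $\kappa^N\le|D|/2$. It will be fixed in Proposition \ref{interior}. Our \emph{data} are an integer $k$, a radius $r$, a function $y\in E$, a weight $t\in[0,1]$, and points
\begin{equation}\label{sep}
\zeta=(\zeta_1,\dots,\zeta_k)\in\overline\cO{}^{\,k},\qquad|\zeta_i-\zeta_j|\ge\kappa d\quad(i\ne j),\qquad d=k^{-1/N}.
\end{equation}
Set $z_i=\Phi_y(\zeta_i)$, $\nu=\eps\sum_i\delta_{\zeta_i}$, $t_1=t$, and $t_i=1$ for $i\ge2$. The weight serves only to switch the first bump on and off. Unless it is mentioned, $t=1$.

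A sequence of data is \emph{convergent} if $k\to\infty$, $\nu\wto\nu_*$ and $y\to y_*$. Data are \emph{admissible} if
\[
k\ge k_0,\qquad\dist(\nu,\nu_*)\le\eta,\qquad\|y-y_*\|\le\varrho .
\]
The thresholds $k_0,\eta,\varrho$ may depend on $\kappa$ and will be adjusted finitely many times. To obtain a property for admissible data, it suffices to prove that it holds eventually along every convergent sequence. \emph{Constants $C,c$ do not depend on $\kappa$}, while $C_\kappa$ may. Note that $\eps\asymp d^N$ and $r/\tau=o(d)$.

There are configurations $\zeta^{0,k}$ satisfying \eqref{sep} with $\frac1k\sum_i\delta_{\zeta_i^{0,k}}\wto\nu_*/m_*$. To construct them, divide $\R^N$ into cubes $q$ of side $\sqrt d$. In each cube meeting $D$, select $k|q\cap D|/|D|+O(1)$ points of the lattice $(|D|/2)^{1/N}d\,\mathbb Z^N$, with $k$ points in total.

For $f\in C(\overline B)$ and $i\ne j$, put
\[
(K_{ij}f)(x)=\int_BK(z_i+rx,z_j+rx')f(x')\,dx' .
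\]
Define $K_{ii}$ in the same way, using the smooth kernel $K-\Gamma_\lambda$. Let $\gamma(\rho)=\rho^{2-N}$ if $N\ge3$, and $\gamma(\rho)=1+|\log\rho|$ if $N=2$. As operators from $\|\cdot\|_\infty$ to $\|\cdot\|_\tau$,
\[
\|K_{ii}\|\le C,\qquad\|K_{ij}\|\le C\gamma(|\zeta_i-\zeta_j|).
\]
The same bounds hold for the first three derivatives in $y$, because $z_i-z_j$ is affine in $y$ with slope $O(|\zeta_i-\zeta_j|)$. By \eqref{sep},
\begin{equation}\label{UI}
\sup_x\ \eps\sum_{\kappa d/8\le|z_j-x|\le\rho}\gamma(|z_j-x|)\le C_\kappa\rho\qquad(0<\rho<1),
\end{equation}
and for $N=2$ the same is true of $\gamma^2$.

Away from the diagonal the kernel is continuous. Hence \eqref{UI} and $\nu\wto\nu_*$ give $\max_i\eps\sum_j\|K_{ij}\|\le C$ for admissible data. In the same way, if $k\to\infty$ and the functions $f_j$ are uniformly bounded, then
\begin{equation}\label{MF}
\eps\sum_jt_j\Big(\int f_j\Big)\delta_{z_j}\wto\beta
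\quad\Longrightarrow\quad
\max_i\Big\|\eps\sum_jt_jK_{ij}f_j-(K\beta)(z_i)\Big\|_\tau\to0 .
\end{equation}
Here $\beta$ has bounded density, so $K\beta$ is continuous.

The field $e_i$ acting on the $i$-th bump is determined by
\begin{equation}\label{system}
e_i+\eps\sum_jt_jK_{ij}s(e_j)=b_i,\qquad b_i(x)=(y-A^{-1}Kh)(z_i+rx).
\end{equation}
Write $|e|=\max_i\|e_i\|_\tau$, and let $e^*_i$ be the constant $v_*(\zeta_i)$.

\begin{proposition}\label{solve}
There is $\delta_2>0$ such that, for admissible data, \eqref{system} has a unique solution with $|e-e^*|\le\delta_2$. If $|\tilde e-e^*|\le\delta_2$ and $\tilde e$ solves \eqref{system} with error $f$, then
\begin{equation}\label{stab}
|\tilde e-e|\le C|f| .
\end{equation}
The solution is $C^1$ in $(\zeta,y,t,r)$, and its $C^{1,\alpha}$ norm in $y$ is at most $C$. Along convergent sequences, $|e-e^*|\to0$.
\end{proposition}

\begin{proof}
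Consider a convergent sequence. By Lemma \ref{bump}, \eqref{MF} and \eqref{vstar}, the error of $e^*$ tends to zero. The linearization at $e^*$ is ${\rm id}+T$, where $(Tf)_i=\eps\sum_jt_jK_{ij}s'(e_j^*)f_j$ is compact.

Suppose $f+Tf=g$ with $|f|=1$. Along a subsequence, $|g|\to a$, and $Tf$, $Tg$ converge in the sense of \eqref{MF} to continuous functions $U$, $U'$. We have $\|U'\|_\infty\le Ca$. Substituting $f=g-Tf$ in the definition of $U$ gives
\[
U+K\big(\phi''(1)U\nu_*\big)=U' .
\]
The operator on the left is a compact perturbation of the identity on $C(\overline\Omega)$. It is injective by \eqref{conv}, so $\|U\|_\infty\le Ca$. Therefore $1\le a+\|U\|_\infty\le Ca$.

It follows that $\|({\rm id}+T)^{-1}\|\le C$ for admissible data. The derivative of the left side of \eqref{system} is uniformly H\"older continuous in $e$. All assertions now follow from the contraction principle and the implicit function theorem.
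\end{proof}

Let $(w_i,\mu_i,s_i)$ be the solution of \eqref{one} with field $e_i$. Define
\begin{equation}\label{v}
\sigma_i=t_i\eps r^{-N}s_i\Big(\frac{\cdot-z_i}r\Big),\qquad\sigma=\sum_i\sigma_i,\qquad v=y-K(\sigma+h/A).
\end{equation}
Along a convergent sequence $\sigma\wto\lambda\one_D$. Hence $v\to v_*$ in $C^1$ near $\partial\Omega$. By \eqref{UI}, uniformly in $\overline\Omega$,
\begin{equation}\label{shape}
v=v_*-\sum_i\one_{B(z_i,\kappa d/4)}\,\Gamma_\lambda*\sigma_i+o(1).
\end{equation}
These balls are disjoint, and $0\le\Gamma_\lambda*\sigma_i\le C$ on the $i$-th ball.

\subsection{The reduced energy and its saddle point}

Define
\[
\cE=\frac12Q(y)+\frac{\langle h,y\rangle}A-\frac{\langle h,Kh\rangle}{2A^2}
+\eps\sum_it_i\phi_r(e_i)+\frac{\eps^2}2\sum_{i,j}t_it_j\langle s_i,K_{ij}s_j\rangle .
\]
Let a dot denote a derivative with respect to the points, $y$ or $t$, at fixed $r$. Use $\phi_r'=s$, \eqref{system} and the symmetry of $K$. The terms containing $\dot s_j$ cancel, and
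\begin{equation}\label{deriv}
\dot\cE=Q(y,\dot y)+\frac{\langle h,\dot y\rangle}A+\eps\dot t\,\phi_r(e_1)
+\eps\sum_it_i\langle s_i,\dot b_i\rangle-\frac{\eps^2}2\sum_{i,j}t_it_j\langle s_i,\dot K_{ij}s_j\rangle .
\end{equation}
Since $Kh\in C^{2,\alpha}(\overline\Omega)$, the functions $y\mapsto\cE(\zeta,y)$ are uniformly bounded in $C^{2,\alpha}$.

\begin{lemma}\label{limit}
For admissible data with $k\to\infty$ and $\nu\wto\bar\nu$, we have $\cE(\zeta,\cdot)\to G(\bar\nu,\cdot)$ in $C^2$.
\end{lemma}

\begin{proof}
The density of $\bar\nu$ is at most $C_\kappa$. By \eqref{conv} and Rellich's theorem, if $\eta$ and $\varrho$ are small, then
\[
Q(\psi)\ge2\|\phi''\|_\infty\int(\psi\circ\Phi_y)^2\,d\bar\nu\qquad\text{on }F .
\]
So $\psi\mapsto\cG(\bar\nu,y+\psi)$ is strictly convex on $F$.

By the $C^{2,\alpha}$ bound it suffices to prove convergence for fixed $y$. Pass to a subsequence with $\sigma\wto\beta$, and put $V=y-K\beta$. By \eqref{MF}, $\max_i\|e_i-V(z_i)\|_\tau\to0$. Lemma \ref{bump} then gives $\beta=\phi'(V)\,(\Phi_y)_\#\bar\nu$. Thus $V$ is a critical point of $\cG(\bar\nu,\cdot)$ on $y+F$, and hence the minimizer. Finally,
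\[
\cE\to\frac12Q(y)+\int\phi(V\circ\Phi_y)\,d\bar\nu+\frac12\langle\beta,K\beta\rangle=\cG(\bar\nu,V).\qedhere
\]
\end{proof}

Applied to $\zeta^{0,k}$ with $\eps=m_*/k$, the lemma shows that $G(\nu_*,\cdot)$ is $C^2$. By Lemma \ref{expansion} and \eqref{coer}, for small $w\in E^+\oplus F$ and $y^-\in E^-$,
\begin{equation}\label{saddle}
\cG(\nu_*,v_*+w)\ge G_*+c\|w\|^2,\qquad\cG(\nu_*,v_*+y^-)\le G_*-c\|y^-\|^2 .
\end{equation}
Convexity in $\psi$ implies that the minimum defining $G(\nu_*,y_*+y^+)$ is attained near $v_*$ when $y^+\in E^+$ is small. Hence $G(\nu_*,y_*)=G_*$, and $y_*$ is a critical point of $G(\nu_*,\cdot)$ on $y_*+(E^-\oplus E^+)$. The Hessian there is negative definite on $E^-$ and positive definite on $E^+$.

Choose small closed balls $B^\pm\subset E^\pm$ about zero so that these signs persist uniformly on $\cY=y_*+B^-+B^+$. Then decrease $\eta$ and increase $k_0$. By Lemma \ref{limit}, each $\cE(\zeta,\cdot)$ is uniformly concave in $y^-$ and uniformly convex in $y^+$, with constants independent of $\kappa$. It has a unique critical point $y(\zeta,r)$ on $\cY$. This point is interior, is $C^1$ in $(\zeta,r)$, and tends to $y_*$ if $k\to\infty$ and $\nu\wto\nu_*$. Set
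\[
\Lambda(\zeta,r)=\cE(\zeta,y(\zeta,r))=\max_{y^-\in B^-}\min_{y^+\in B^+}\cE(\zeta,y_*+y^-+y^+).
\]

\subsection{The maximization problem}

If $N\ge3$, we fix $r$ by $\eps=m_*/k$. We then consider the admissible $\zeta$ having as many points in each $\overline{\cO_j}$ as $\zeta^{0,k}$. If $N=2$, we consider all admissible pairs $(\zeta,r)$. In both cases we obtain a nonempty compact set $\mathcal C_k$ of pairs. Let
\[
(\zeta^k,r_k)\quad\text{be a maximum point of }A^2\Lambda\text{ on }\mathcal C_k,
\]
and denote the corresponding measure by $\nu_k$.

\section{The limit behavior of the maximizers}\label{s4}

\begin{proposition}\label{equi}
We have $\nu_k\wto\nu_*$.
\end{proposition}

\begin{proof}
Let $\bar\nu$ be a subsequential limit. We first claim that
\begin{equation}\label{claim}
\bar\nu(\overline{\cO_j})\le\nu_*(\cO_j)\ \text{ for all }j,\qquad
\max_{B^-}\min_{B^+}G(\bar\nu,y_*+y^-+y^+)\ge G_* .
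\end{equation}
For $N\ge3$ this follows by comparison with $\zeta^{0,k}$ and Lemma \ref{limit}.

For $N=2$, use $\zeta^{0,k}$ with $k\eps=(1+\delta)m_*$, where $\delta>0$ is small. Since $G_*=0$, its reduced energy satisfies $\liminf\Lambda\ge\delta m_*\inf\phi>0$. By \eqref{scales}, every pair with $k\eps\ge(1+2\delta)m_*$ has an amplitude $A$ that is smaller by a factor exponential in $k$. As $\Lambda$ is bounded, the maximizers eventually satisfy $\Lambda>0$ and $k\eps\le(1+2\delta)m_*$. This proves \eqref{claim}.

Each $y^-\in B^-$ is constant on each $\cO_j$, and $v_*\le1$. Hence \eqref{claim} and \eqref{saddle} give
\[
\min_{B^+}G(\bar\nu,y_*+y^-+y^+)\le\cG(\bar\nu,v_*+y^-)\le\cG(\nu_*,v_*+y^-)\le G_*-c\|y^-\|^2 .
\]
By \eqref{claim}, equality must hold throughout at $y^-=0$. So $\bar\nu$ is supported in $D$ and $\bar\nu(\cO_j)=\nu_*(\cO_j)$ for all $j$. Moreover, $v_*$ is a local minimizer of $\cG(\bar\nu,\cdot)$ on $v_*+(E^+\oplus F)$.

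Differentiate in a direction $w\in(E^+\oplus F)\cap C^1(\overline\Omega)$. As $\nabla v_*=0$ on $D$,
\[
0=Q(v_*,w)+M\int w\,d\bar\nu=M\int w\,d(\bar\nu-\nu_*).
\]
The last integral also vanishes for $w\in E^-$, because the masses agree. This gives $\bar\nu=\nu_*$ for $N\ge3$. For $N=2$ the conclusion is the same, since any test function can be made orthogonal to $\varphi_1$ by changing it away from $D$.
\end{proof}

\begin{proposition}\label{interior}
If $\kappa$ is small enough, then for all large $k$ the points of $\zeta^k$ lie in $\cO$ and their mutual distances are larger than $\kappa d$.
\end{proposition}

\begin{proof}
Write $\zeta=\zeta^k$, $r=r_k$ and $y=y(\zeta,r)$. These data form a convergent sequence. Suppose that along a subsequence, after relabeling, $\zeta_1\in\overline{\cO_j}$ and
\begin{equation}\label{active}
\zeta_1\in\partial\cO_j\qquad\text{or}\qquad|\zeta_1-\zeta_2|=\kappa d .
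\end{equation}

\emph{Step 1. The field of the other bumps.} Let $e^t$ solve \eqref{system} with weight $t$, and let $\sigma'$, $v'$ be given by \eqref{v} at $t=0$. Then $e_1^0=v'(z_1+r\,\cdot)$. By \eqref{shape}, $|v'|\le C$, and therefore
\begin{equation}\label{lap}
|\Delta v'-\sigma'|\le C .
\end{equation}
Let $U=\Phi_y(\cO_j)$, and let $\bar v=v'(x_0)$ be the maximum of $v'$ on $\overline U$. Again by \eqref{shape}, $\bar v\to1$, while $v'\le\bar v-\delta_1/2$ within distance $d$ of $\partial U$.

Suppose $B(x,d)\subset U$ and $|x-z_i|\le4\kappa d$ for some $i\ge2$. Then $\sigma'$ has mass at least $\eps M/2$ in $B(x,5\kappa d)$. The mean of $v'$ over $\partial B(x,d)$ is at most $\bar v$. So Green's formula and \eqref{lap} give
\begin{equation}\label{lieb}
\bar v-v'(x)\ge\int_{B(x,d)}\big(\Gamma_0(|x'-x|)-\Gamma_0(d)\big)\Delta v'(x')\,dx'\ge\omega(\kappa)d^2,
\end{equation}
where $\omega(\kappa)=c(\Gamma_0(5\kappa)-\Gamma_0(1))-C\to\infty$ as $\kappa\to0$.

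\emph{Step 2. A better position.} Take $\kappa$ so small that $\omega(\kappa)>0$. Then $x_0$ is at distance more than $d$ from $\partial U$, and more than $4\kappa d$ from $z_2,\dots,z_k$. Replace $\zeta_1$ by $\Phi_y^{-1}(x_0)$ and call the result $\hat\zeta$. By Proposition \ref{equi}, $(\hat\zeta,r)\in\mathcal C_k$.

At $t=0$ the equations for $i\ge2$ do not involve the first point. By \eqref{MF} and uniqueness, $\hat e^0_i=e^0_i$ for $i\ge2$ and $\hat e_1^0=v'(x_0+r\,\cdot)$. In particular, the two configurations have the same energy at $t=0$. This remains true for nearby $y$.

On $B(x_0,2Rr)$ the function $\bar v-v'$ is nonnegative, has bounded Laplacian, and vanishes at the center. Harnack's inequality gives $\hat e_1^0\ge\bar v-Cr^2$. On the other hand, \eqref{active} and Step 1 give $e_1^0\le\bar v-\omega(\kappa)d^2$. Since $\phi_r'=s\ge0$ and $\int s\ge M/2$,
\begin{equation}\label{gain}
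\phi_r(\hat e^0_1)-\phi_r(e_1^0)\ge\frac M2\big(\omega(\kappa)d^2-Cr^2\big).
\end{equation}

\emph{Step 3. Switching the bump on.} The fields $e_i^0-\eps tK_{i1}s(e^0_1)$ solve \eqref{system} with weight $t$, up to an error bounded by
\[
C\max_i\eps^2\sum_l\|K_{il}\|\,\|K_{l1}\| .
\]
If $N=2$, this is at most $C\eps\le Cd^2$ by Cauchy--Schwarz, \eqref{UI} for $\gamma^2$, and $\nu_k\wto\nu_*$.

If $N\ge3$, the error is $o(d^2)$. Indeed, $\eps\|K_{l1}\|\le C_\kappa d^2$ for all $l$, and $\eps\|K_{l1}\|=o(d^2)$ when $|\zeta_l-\zeta_1|\ge\sqrt d$. The sum of $\eps\|K_{il}\|$ over the remaining indices tends to zero uniformly in $i$, by \eqref{UI}.

In both cases \eqref{stab} yields $\|e_1^t-e_1^0\|_\tau\le Cd^2$. The same estimate holds for $\hat e$.

\emph{Step 4. Conclusion.} By \eqref{deriv}, \eqref{gain} and Step 3,
\[
\cE(\hat\zeta,y)-\cE(\zeta,y)=\eps\int_0^1\big(\phi_r(\hat e_1^t)-\phi_r(e_1^t)\big)\,dt\ge\eps d^2\big(c\,\omega(\kappa)-C\big).
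\]
Differentiate the equality in $y$. By Proposition \ref{solve}, the gradient of $\cE(\hat\zeta,\cdot)|_\cY$ at $y$ has size at most $C\eps$. Uniform concavity and convexity give $\|y(\hat\zeta,r)-y\|\le C\eps$, and so $|\Lambda(\hat\zeta,r)-\cE(\hat\zeta,y)|\le C\eps^2\le C\eps d^2$. Therefore
\[
\Lambda(\hat\zeta,r)-\Lambda(\zeta,r)\ge\eps d^2\big(c\,\omega(\kappa)-C\big).
\]
The constants do not depend on $\kappa$. For small $\kappa$ the right side is positive, contradicting maximality.
\end{proof}

\section{Existence of solutions with arbitrarily many bumps}\label{s5}

\begin{proof}[\bf Proof of Theorems \ref{thm1} and \ref{thm2}]
Fix $\kappa$ as in Proposition \ref{interior}, and consider the maximizer for large $k$. By Section \ref{s4}, no inequality constraint is active. Hence $(\zeta^k,y(\zeta^k,r_k))$ is a critical point of $\cE$ in the variables $\zeta$ and $y\in\cY$. Since $(\zeta,y)\mapsto(z,y)$ is a change of variables, we may now treat $z$ and $y$ as independent.

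\emph{The multipliers vanish.} By \eqref{deriv} and the symmetry of $K$,
\[
0=\partial_{z_i}\cE=\frac\eps r\int_Bs_i\nabla e_i .
\]
Differentiate \eqref{one} in $x$ and integrate against $s_i$. We have $\int s_i\nabla w_i=0$, and $\int s_i\nabla(\Gamma^r*s_i)=0$ because $\nabla\Gamma^r$ is odd. Thus $\mu_i=0$. From \eqref{system}, \eqref{v} and \eqref{scales}, we obtain on $\overline B$
\begin{equation}\label{inside}
v(z_i+rx)=e_i-\tau\Gamma^r*s_i=-\tau w_i(x),\qquad A\sigma(z_i+rx)=(A\tau w_i(x))_+^p .
\end{equation}

\emph{The equation for $v$.} Criticality in $y$, formula \eqref{deriv} and the definition of $K$ give
\begin{equation}\label{weak}
Q(v,w)+\langle\sigma+h/A,w\rangle=0\qquad\text{for all }w\in E^-\oplus E^+\oplus F .
\end{equation}
For $N\ge3$ this space is $H^1_0(\Omega)$.

For $N=2$ one direction remains, and we use criticality in $r$. Inserting \eqref{system} and the definition of $\phi_r$ into $\cE$ shows that $A^2\cE=\mathcal D(Ay,A\sigma)$, where
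\[
\mathcal D(Y,\Sigma)=\frac12Q(Y)+\langle Y,\Sigma+h\rangle-\frac12\langle\Sigma+h,K(\Sigma+h)\rangle+\frac p{p+1}\int_\Omega\Sigma^{\frac{p+1}p}.
\]
By \eqref{inside}, $\partial_\Sigma\mathcal D=Av+\Sigma^{1/p}$ vanishes where $\Sigma=A\sigma$ is positive. The function $\Sigma$ is nonnegative and $C^1$ in $(x,r)$, so $\partial_r\Sigma=0$ elsewhere. Consequently, at fixed $z$ and $y$,
\[
0=\partial_r(A^2\cE)=A\,\frac{dA}{dr}\big(Q(y)+\langle\sigma+h/A,y\rangle\big).
\]
Since $dA/dr\ne0$, \eqref{weak} holds for $w=y$. This is the missing direction, because $\langle y,\varphi_1\rangle=\langle v_*,\varphi_1\rangle>0$. In every dimension, therefore,
\begin{equation}\label{final}
-\Delta v-\lambda v=-\sigma-h/A\quad\text{in }\Omega .
\end{equation}

\emph{The sign of $v$.} Outside the balls $B(z_i,\kappa d/4)$ we have $v>0$ in $\Omega$. This follows from \eqref{shape}, the $C^1$ convergence near $\partial\Omega$, and Hopf's lemma for $v_*$. On the boundary of the annulus $Rr<|x-z_i|<\kappa d/4$, \eqref{shape} and \eqref{inside} give $v\ge c\tau$. Inside the annulus,
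\[
(-\Delta-\lambda)(v-c\tau)=\lambda c\tau-h/A\ge0,
\]
because $A\tau\to\infty$. The maximum principle in small domains yields $v\ge c\tau$ there.

Set $A_k=A$ and $u_k=-A_kv$. We have shown that $u_k<0$ in $\Omega\setminus\bigcup_iB(z_i,Rr)$. By \eqref{inside}, $A\sigma=(u_k)_+^p$ in all of $\Omega$. So \eqref{final} says that $u_k$ solves \eqref{P}, and $u_k\in C^{2,\alpha}(\overline\Omega)$ by elliptic regularity.

From \eqref{system} and \eqref{sep} we get $\|\nabla e_i\|_\infty\le C_\kappa r=o(\tau)$. By Lemma \ref{bump} and \eqref{one}, $w_i-W_{v_*(\zeta_i)}\to0$ in $C^1(\overline B)$, uniformly in $i$. Each set $\{w_i>0\}$ is therefore nonempty and connected. Hence $\{u_k>0\}$ has exactly $k$ components. With Lemma \ref{lemN}, this proves Theorem \ref{thm1}.

Finally, $(u_k)_+^p/A_k=\sigma\wto\lambda\one_D$. The sum in \eqref{shape} is bounded and has $L^1$ norm $O(d)$, so $v\to v_*$ in every $L^q(\Omega)$ with $q<\infty$. The formulas for $A_k$ follow from \eqref{scales}, with $k\eps=m_*$ if $N\ge3$ and $k\eps\to m_*=\lambda|D|$ if $N=2$. This proves Theorem \ref{thm2}.
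\end{proof}

\end{document}
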